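\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\begin{document}

\title{Jones slopes, normal surfaces and skein modules at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a knot in $S^3$. The degrees of its coloured Jones polynomials grow quadratically, and the slope conjecture asserts that the growth rates, the Jones slopes, are boundary slopes of essential surfaces. We show, for every knot, that each Jones slope is the boundary slope of an embedded normal surface, in every triangulation of the exterior with one boundary vertex. We do not show that this surface is essential, so the conjecture remains open in general. We do prove it whenever the Kauffman bracket skein module is generically finitely generated over the meridian. In particular, it holds for all but finitely many of the knots obtained by twisting one component of any given two-bridge link along the other.
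\end{abstract}

\section{Introduction}

Several conjectures relate the coloured Jones polynomials of a knot to the topology of its exterior. The slope conjecture of Garoufalidis \cite{G1} concerns only their degrees. It predicts that the suitably normalized quadratic coefficients of the degrees are boundary slopes of essential surfaces.

The conjecture has been proved for alternating and torus knots \cite{G1}, adequate knots \cite{FKP}, $2$--fusion knots \cite{DG,GV}, many cables \cite{KT}, graph knots \cite{MT}, and families of Montesinos knots \cite{GLV} and of Whitehead doubles \cite{BMT}, among others. These proofs compute the degree from a state sum and compare it with a list of surfaces. For a general knot, cancellations in the state sum prevent such a computation.

A second approach uses the linear recursion satisfied by the coloured Jones polynomials \cite{GL}. The Jones slopes are slopes of the Newton polygon of this recursion \cite{G2}, while the slopes of the $A$--polynomial are boundary slopes \cite{CCGLS}. The AJ conjecture identifies the classical limit of the recursion with the $A$--polynomial, and L\^e \cite{L1} showed how finite generation of the skein module can be used to compare the two. However, the Newton polygon may change in the classical limit, so even the AJ conjecture does not formally imply the slope conjecture.

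In this paper we obtain surfaces from Jones slopes without computing any degree. Our first result, Theorem 3.1, holds for all knots: a Jones slope is the slope of an embedded normal surface in any triangulation with one boundary vertex. Such a triangulation has only finitely many normal slopes \cite{JS}. We know of no earlier theorem that produces embedded surfaces from the Jones slopes of an arbitrary knot in an arbitrary triangulation. The closest results relate the recursion to the gluing equations of the octahedral decomposition of a diagram \cite{DeG}, and skein modules to quantized gluing equations \cite{GY,PP}.

Theorem 3.1 falls short of the slope conjecture, since a normal surface need not be essential. Our second result, Theorem 3.3, gives the full conjecture under a finiteness hypothesis of the kind used in \cite{L1}. We replace the classical limit by a root of unity of large order. There the Newton polygon is unchanged, and the Chebyshev map of Bonahon and Wong \cite{BW,L2} still connects the skein module with the character variety. We verify the hypothesis for twist families arising from two-bridge links (Corollary 3.4).

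Both proofs start from the twist. It acts on the $n$--th colour by $\pm A^{n^2-1}$, a scalar of non-zero degree. As a result, a Jones slope determines a non-archimedean seminorm on skeins which is expanded, at a known rate, by every boundary curve of a different slope. We show that such a seminorm forces the existence of a normal surface. The linear algebra behind this step is a form of the tropical Nullstellensatz \cite{GP,ABG}.

Sect.\ 2 fixes the notation and Sect.\ 3 states the results. In Sect.\ 4 we construct the seminorm. In Sect.\ 5 we derive the skein relations attached to the cells of a triangulation, and in Sect.\ 6 we deduce Theorem 3.1. The last section treats finitely generated skein modules.

\section{Skein modules and Jones slopes}

The Kauffman bracket skein module ${\cal S}(X)$ of an oriented $3$--manifold $X$ is spanned over ${\mathbb C}[A^{\pm1}]$ by the isotopy classes of framed links, including $\emptyset$. The relations say that a crossing is $A$ times one smoothing plus $A^{-1}$ times the other, and that a trivial circle equals $-A^2-A^{-2}$. We write ${\cal S}_\zeta(X)$ for the specialization at $A=\zeta$.

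If $T$ is a torus in $\partial X$, the algebra ${\cal S}(T\times I)$ acts on ${\cal S}(X)$ by adding links next to $T$. Define $T_d$ by $T_d(z+z^{-1})=z^d+z^{-d}$. If $v\in H_1(T)$ is $d$ times the class of a simple curve $c$, put $(v)=T_d(c)$, the framing being parallel to $T$. By \cite{FG}, the elements $(v)=(-v)$ form a basis of ${\cal S}(T\times I)$, and
$$(v)(w)=A^{\langle v,w\rangle}(v+w)+A^{-\langle v,w\rangle}(v-w),\eqno(2.1)$$
where $\langle\ ,\ \rangle$ is the intersection form, with a suitable sign.

From now on $X$ is the exterior of a knot $K\subset S^3$, with meridian $\mu$ and preferred longitude $\lambda$. The curve $a\mu+b\lambda$ has slope $a/b$. For $y\in{\cal S}(X)$ and $n\geq1$, let $J_n(y)$ be the bracket in $S^3$ of $K\cup y$, where $K$ has framing zero and carries the $n$--dimensional colour. Thus $J_n=J_n(\emptyset)$ is the coloured Jones polynomial.

Let $\Bbbk={\mathbb C}(A)$, and let ${\cal F}$ be the space of sequences in $\Bbbk$, two sequences being identified if they agree for large $n$. The operators
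$$(Mf)_n=A^{2n}f_n,\qquad (Lf)_n=f_{n+1}$$
are invertible on ${\cal F}$ and satisfy $LM=A^2ML$. Non-zero polynomials in $M$ are invertible too, so ${\cal F}$ is a vector space over $\Bbbk(M)$. For a simple curve $c=a\mu+b\lambda$,
$$J(c\,y)=(u+u^{-1})J(y),\qquad u=(-1)^aA^{ab}M^aL^b.\eqno(2.2)$$
This is well known, see \cite{L1}. For $\mu$ and $\lambda$ it expresses the encircling and fusion rules. For $b=1$ it follows by conjugating with powers of the twist $(-1)^{n-1}A^{n^2-1}$, and the remaining cases follow from $(2.1)$.

We shall use two further known facts.
\begin{description}
\item{\rm a)} For every $y$, the sequences $L^iJ(y)$, $i\in{\mathbb Z}$, span a finite dimensional space over $\Bbbk(M)$. This is the $q$--holonomicity of the coloured Jones function of a link \cite{GL}.
\item{\rm b)} For large $n$, the highest and lowest degrees $\deg^\pm_AJ_n$ are quasi-polynomials in $n$ of degree at most two, with rational coefficients \cite{G2}.
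\end{description}
The {\it Jones slopes} of $K$ are the cluster points of the two sequences
$$-n^{-2}\deg_A^\pm J_n.$$
With $q=A^{-4}$ this is the definition of \cite{G1}. The {\it slope conjecture} states that each of them is the boundary slope of an essential surface in $X$. Passing to the mirror image exchanges the two sequences up to sign and changes the sign of all slopes. We may therefore restrict attention to $\deg_A^+$.

\section{The main results}

A triangulation of $X$ is a decomposition into tetrahedra with faces glued in pairs. It need not be simplicial. A {\it normal surface} is a properly embedded surface meeting each tetrahedron in normal triangles and quadrilaterals. It has {\it slope} $s$ if its boundary contains an essential curve of $\partial X$ of slope $s$.
\medskip

\noindent{\bf 3.1. Theorem} {\sl Let $K$ be any knot in $S^3$ and let ${\cal T}$ be a triangulation of its exterior with exactly one vertex on the boundary. Then every Jones slope of $K$ is the slope of a normal surface in ${\cal T}$.}
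\medskip

\noindent{\bf 3.2. Corollary} {\sl Every Jones slope is the slope of one of the finitely many vertex normal surfaces of ${\cal T}$. If ${\cal T}$ has $t$ tetrahedra, any two Jones slopes $a/b$ and $a'/b'$, in lowest terms, satisfy $|ab'-a'b|\leq2^{14t+3}$.}
\medskip

\noindent{\it Proof} Jaco and Sedgwick \cite{JS} showed that in such a triangulation every normal slope is the slope of a vertex surface. The normal coordinates of a vertex surface are at most $2^{7t-1}$ \cite{HLP}, so it meets each edge at most $2^{7t+1}$ times. This bounds the coordinates of its slope in a basis of $H_1(\partial X)$ formed by two boundary edges.
\medskip

We call ${\cal S}(X)$ {\it generically finite} if there is a non-zero $P\in{\mathbb C}[A^{\pm1},\mu]$ such that ${\cal S}(X)[P^{-1}]$ is finitely generated over ${\mathbb C}[A^{\pm1},\mu,P^{-1}]$.
\medskip

\noindent{\bf 3.3. Theorem} {\sl If ${\cal S}(X)$ is generically finite, every Jones slope of $K$ is a slope of the Newton polygon of the $A$--polynomial, abelian factor included. Hence $K$ satisfies the slope conjecture.}
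\medskip

\noindent{\bf 3.4. Corollary} {\sl Let $K\cup C$ be a two-bridge link with two components, and let $K_m\subset S^3$ be obtained from $K$ by $1/m$ surgery on $C$. Then $K_m$ satisfies the slope conjecture for all but finitely many $m\in{\mathbb Z}$.}
\medskip

\noindent{\it Remark} By Theorem 3.1, the slope conjecture would follow from a purely topological statement: a slope which is normal in every triangulation with one boundary vertex is a boundary slope. We do not know whether this statement is true.

\section{The degree function associated with a Jones slope}

Let $F=\overline{\Bbbk}((M^{-1}))$, and let $\deg$ be the degree in $M$. A {\it difference module} is a finite dimensional vector space $V$ over $F$ with a bijection $L$ that is semilinear for $M\mapsto A^2M$. We call $V$ {\it pure of slope $s$} if there is a function $d:V\to{\mathbb Q}\cup\{-\infty\}$, finite except at $0$, with
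$$d(v+v')\leq\max(d(v),d(v')),\quad d(pv)=\deg p+d(v),\quad d(Lv)=d(v)-s$$
for $p\in F$. An operator $\sum_ip_iL^i$ {\it has slope $s$} if the maximum of $\deg p_i-si$ is attained for at least two values of $i$.

We recall the formal slope decomposition, see \cite{S} and Ch.\ 12 of \cite{PS}. These references take ${\mathbb C}$ as the field of constants, and $\overline{\Bbbk}$ is abstractly isomorphic to ${\mathbb C}$.
\medskip

\noindent{\bf 4.1. Proposition} {\sl Every difference module is a direct sum $V=\bigoplus_sV_s$ with $V_s$ pure of slope $s$. If $v$ generates $V$, then $V_s\neq0$ if and only if the operator of least order annihilating $v$ has slope $s$.}
\medskip

Purity is usually defined by requiring the minimal operator of a cyclic vector $v$ to have the single slope $s$. The function $d$ is then given by $d(\sum_ip_iL^iv)=\max_i(\deg p_i-si)$, where $0\leq i<\dim V$.

There are no non-zero homomorphisms between pure modules of different slopes. Indeed, since $F$ is complete, a linear map $\varphi$ satisfies $d(\varphi v)\leq d(v)+C$ for some $C$, and we may apply this to $L^iv$ for all $i\in{\mathbb Z}$. All of this applies equally with $L^p$ in place of $L$.

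The next lemma is essentially contained in \cite{G2}.
\medskip

\noindent{\bf 4.2. Lemma} {\sl Let $s$ be a cluster point of $-n^{-2}\deg_A^+J_n$, let $U\subset{\cal F}$ be a finite dimensional $L$--stable $\Bbbk(M)$--subspace containing $J$, and put $V=F\otimes_{\Bbbk(M)}U$. Then $J$ has a non-zero component in $V_s$, and the operator of least order annihilating $J$ has slope $s$.}
\medskip

\noindent{\it Proof} By b), we have $\deg^+_AJ_n=-sn^2+\beta n+\gamma$ for large $n$ in some residue class modulo an integer $p$. Let $\sum_ip_i(M)L^{pi}$ be an operator of least order in $L^p$ annihilating $J$, with polynomial coefficients. It remains of least order over $F$. For $n$ in the given class, its $i$--th term applied to $J$ has $A$--degree
$$\deg^+_AJ_n+2n(\deg p_i-spi)+O(1).$$
The terms add up to zero, so the maximum of $\deg p_i-spi$ is attained twice.

By Prop.\ 4.1, the $L^p$--module generated by $J$ has a non-zero pure submodule of slope $ps$. It projects to zero in $V_{s'}$ for $s'\neq s$. Hence $J$ cannot project to zero in $V_s$. The last assertion follows from Prop.\ 4.1 by taking $U$ to be generated by $J$.
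\medskip

For a simple boundary curve $c=a\mu+b\lambda$, put
$$\ell(c)=|a-sb|.$$
This is proportional to the geometric intersection number of $c$ with the slope $s$.
\medskip

\noindent{\bf 4.3. Corollary} {\sl Let ${\cal N}\subset{\cal S}(X)$ be a finitely generated ${\cal S}(\partial X\times I)$--submodule containing $\emptyset$. There is a function $D:{\cal N}\to{\mathbb Q}\cup\{-\infty\}$ with $D(\emptyset)>-\infty=D(0)$ such that
$$D(y+y')\leq\max(D(y),D(y')),\qquad D(fy)=D(y)$$
for $0\neq f\in{\mathbb C}[A^{\pm1}]$, and
$$D(c\,y)\leq D(y)+\ell(c),\quad\text{with equality if }\ell(c)>0.\eqno(4.1)$$}

\noindent{\it Proof} By a) and $(2.2)$, $J({\cal N})$ lies in a space $U$ as in Lemma 4.2. Let $D(y)$ be the value of $d$ on the component of $J(y)$ in $V_s$. The operator $u$ of $(2.2)$ changes $d$ by exactly $a-sb$, and $u^{-1}$ changes it by the opposite amount. This gives $(4.1)$.

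\section{Skein relations carried by a triangulation}

Let ${\cal T}$ be as in Theorem 3.1, with set of edges $E$. We identify an edge with the corresponding basis vector of ${\mathbb Z}^E$. The boundary consists of two triangles and three edges $e_1,e_2,e_3$. Let $c_i$ be the simple curve parallel to $e_i$.

Attach an external collar to $X$. Choose a small ball around each vertex, and a much thinner tube around each edge joining the balls at its ends. For $k\in{\mathbb N}_0^E$, consider the links which run through the tube of $e$ in $k_e$ parallel strands, for each $e$, and otherwise lie in the balls. Let $W(k)\subset{\cal S}(X)$ be their span.

Any braiding or twisting of the strands in a tube can be moved into a ball, and the tangles in a ball with given endpoints are spanned by the crossingless ones. Hence $W(k)$ is finitely generated. If all $k_e$ are even, $W(k)$ contains a trivial link, and thus a non-zero multiple of $\emptyset$.
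\medskip

\noindent{\bf 5.1. Proposition} {\sl Let $k\in{\mathbb N}_0^E$. If $e,f,g$ are the sides of a face, then
$$W(k+e)\subset W(k+f+g).\eqno(5.1)$$
If $(e,e')$, $(f,f')$, $(g,g')$ are the pairs of opposite edges of a tetrahedron, in any order, then
$$W(k+e+e')\subset W(k+f+f')+W(k+g+g').\eqno(5.2)$$
If $\{i,j,l\}=\{1,2,3\}$ and $h\in\{1,2,3\}$, then
$$c_iW(k+e_j+e_l)\subset W(k)+\sum_{r=1}^3W(k+2e_r),\eqno(5.3)$$
$$W(k+2e_h)\subset c_iW(k+e_j+e_l)+W(k)+\sum_{r\neq h}W(k+2e_r).\eqno(5.4)$$}

\noindent{\it Proof} Let $\tau$ be a framed tangle outside the balls and tubes, with ends on the balls. By a {\it completion} of $\tau$ we mean a link made of $\tau$, of $k_e$ strands in the tube of each edge $e$, and of arbitrary tangles in the balls.

Suppose that $\tau$ can be isotoped, outside the balls and tubes and with its ends sliding on the balls, to a system of $v_e$ arcs parallel to each edge $e$. Then its completions span $W(k+v)$. Indeed, we may widen the tubes to contain these arcs, and the motion of the endpoints is absorbed, reversibly, in the tangles inside the balls. Thus it suffices to find relations among tangles $\tau$ with common endpoints.

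For $(5.1)$, take an arc in the face parallel to $e$. It slides across the face to an arc running along $f$, through the ball at the opposite vertex, and along $g$.

For $(5.2)$, the part of the open tetrahedron outside the balls and tubes is a ball. Choose an endpoint at each of its four truncated corners, and view the tetrahedron as a square with its two diagonals. The three pairs of arcs parallel to opposite edges are then a crossing and its two smoothings. The Kauffman relation among them has invertible coefficients, whatever their framings, so it can be solved for any one of them.

For $(5.3)$ and $(5.4)$, push $e_j$ and $e_l$ into the collar just beyond the tubes, keeping their ends on the ball of the boundary vertex. Call this tangle $\tau$, and place $c_i$ further out. In the projection to $\partial X$, the curve $c_i$ crosses each of $e_j$ and $e_l$ once, and it has one arc in each boundary triangle.

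Smooth both crossings. Each arc of $c_i$ is then prolonged by a half of $e_j$ and a half of $e_l$, and joins two corners of its triangle. If one arc receives the two halves meeting at the corner opposite to $e_i$, so does the other, and both arcs can be pushed into the ball. In the other three states we obtain two arcs parallel to $e_i$, two parallel to $e_j$, or two parallel to $e_l$. Thus
$$c_i\tau=\epsilon_0\tau_0+\epsilon_1\tau_1+\epsilon_2\tau_2+\epsilon_3\tau_3$$
with invertible coefficients $\epsilon_r$. The completions of $\tau_0$ lie in $W(k)$, those of $\tau_r$ span $W(k+2e_r)$ for $r=1,2,3$, and those of $\tau$ span $W(k+e_j+e_l)$. This gives $(5.3)$, and solving for $\tau_h$ gives $(5.4)$.

\section{Proof of Theorem 3.1}

Applying $D$ to Prop.\ 5.1 gives inequalities for a function on a lattice. The following lemma replaces that function by a linear one. It is a variant of the tropical Nullstellensatz of Grigoriev and Podolskii \cite{GP}, and the proof uses the Minkowski sum construction found there and in \cite{ABG}.

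Let $P_1,\dots,P_m$ be finite non-empty subsets of ${\mathbb Z}^E\times{\mathbb Q}$. Let $\Omega$ be the set of lattice points of the polytope
$$\sum_{j=1}^m{\rm conv}\big(\{0\}\cup\{v:(v,\alpha)\in P_j\}\big).$$

\noindent{\bf 6.1. Lemma} {\sl Suppose that $\Phi:\Omega\to{\mathbb R}\cup\{-\infty\}$ is finite at $0$ and satisfies
$$\Phi(k)\leq\max_{(v,\alpha)\in P_j}\big(\Phi(k+v)+\alpha\big)$$
for every $j$ and $k$ for which all the arguments lie in $\Omega$. Then there is $w\in{\mathbb Q}^E$ with
$$\max_{(v,\alpha)\in P_j}(w\cdot v+\alpha)\geq0\qquad\text{for all }j.$$}

\noindent{\it Proof} Fix $\varepsilon>0$. Let $Q_j$ be the convex hull of the origin and the points $(v,\alpha+\varepsilon)$ with $(v,\alpha)\in P_j$. Put $Q=\sum_jQ_j$ and $\psi(k)=\max\{t:(k,t)\in Q\}$. Choose $k\in\Omega$ maximizing $\Phi+\psi$. The maximum is finite, since $0\in\Omega$.

The function $\psi$ is concave and piecewise linear on a polytope. Hence there is $w\in{\mathbb R}^E$ such that $(k,\psi(k))$ maximizes $(x,t)\mapsto w\cdot x+t$ on $Q$. Write $(k,\psi(k))=\sum_jq_j$ with $q_j\in Q_j$. Each $q_j$ maximizes the same functional on $Q_j$.

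Suppose that, for some $j$, we had $w\cdot v+\alpha+\varepsilon<0$ for all $(v,\alpha)\in P_j$. Then $q_j=0$. Replacing $q_j$ by $(v,\alpha+\varepsilon)$ shows that $k+v\in\Omega$ and
$$\psi(k+v)\geq\psi(k)+\alpha+\varepsilon$$
for all $(v,\alpha)\in P_j$. For one of these pairs $\Phi(k+v)\geq\Phi(k)-\alpha$. Adding the two inequalities contradicts the choice of $k$.

Thus for every $\varepsilon>0$ there are pairs $(v_j,\alpha_j)\in P_j$ for which the linear system $w\cdot v_j+\alpha_j\geq-\varepsilon$ is solvable. One choice of pairs occurs for arbitrarily small $\varepsilon$. The set of $\varepsilon$ for which this system is solvable is a projection of a polyhedron, so it is closed and contains $0$. As the data are rational, there is a rational solution.
\medskip

Let $s$ be a Jones slope, as in Sect.\ 4, and put $\ell_i=\ell(c_i)$.
\medskip

\noindent{\bf 6.2. Proposition} {\sl There is $w\in{\mathbb Q}^E$ such that, in the notation of Prop.\ 5.1 and with $w_i=w_{e_i}$,
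$$w_e\leq w_f+w_g,\eqno(6.1)$$
$$w_e+w_{e'}\leq\max(w_f+w_{f'},\,w_g+w_{g'}),\eqno(6.2)$$
$$\ell_i+w_j+w_l\leq\max(0,2w_1,2w_2,2w_3)\quad\text{if }\ell_i>0,\eqno(6.3)$$
$$2w_h\leq\max\big(\ell_i+w_j+w_l,\ 0,\ 2w_r\ (r\neq h)\big).\eqno(6.4)$$}

\noindent{\it Proof} After subtracting its left hand side, each inequality has the form of the conclusion of Lemma 6.1. This defines the sets $P_j$, and hence the finite set $\Omega$.

Choose $k_0\in(2{\mathbb N})^E$ such that all points of $k_0+\Omega$ have coordinates at least $2$. Let ${\cal N}$ be generated by $\emptyset$ and the $W(k_0+k)$ with $k\in\Omega$. Take $D$ from Cor.\ 4.3 and put
$$\Phi(k)=\max\{D(y):y\in W(k_0+k)\}.$$
The maximum exists because $W(k_0+k)$ is finitely generated, and $\Phi(0)\geq D(\emptyset)>-\infty$.

The inclusions $(5.1)$--$(5.4)$ now give the hypotheses of Lemma 6.1 corresponding to $(6.1)$--$(6.4)$. For $(6.3)$ we use the equality in $(4.1)$, and for $(6.4)$ the inequality.
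\medskip

We now construct the surface. The triangle inequalities $(6.1)$ imply that $w\geq0$. Multiplying $w$ and $\ell$ by the same positive integer, we may assume that all $w_e$ are even integers.

By $(6.2)$, the vertices $a,b,c,d$ of any tetrahedron can be labelled so that
$$w_{ab}+w_{cd}\leq w_{ac}+w_{bd}=w_{ad}+w_{bc}.$$
Take $\frac12(w_{ac}+w_{bd}-w_{ab}-w_{cd})$ quadrilaterals separating $ab$ from $cd$. At the four vertices take respectively
$$\tfrac12(w_{ab}+w_{ac}-w_{bc}),\qquad \tfrac12(w_{ab}+w_{bc}-w_{ac}),$$
$$\tfrac12(w_{cd}+w_{ac}-w_{ad}),\qquad \tfrac12(w_{cd}+w_{ad}-w_{ac})$$
triangles. These five numbers are non-negative integers, and the discs meet each edge $e$ in $w_e$ points. The normal arcs on a face are determined by the weights of its sides. Hence the discs fit together into an embedded normal surface $S$.

It remains to find the slope of $S$. Let $w_{\max}=\max(w_1,w_2,w_3)$. The normal curve $\partial S$ contains $\frac12(w_1+w_2+w_3)-w_{\max}$ circles around the vertex. Removing them leaves a normal curve with weights
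$$x_i=2w_{\max}-w_j-w_l\geq0,$$
one of which is the sum of the other two. This is a family of parallel essential curves, whose geometric intersection number with $c_i$ is $x_i$.

By $(6.3)$, $\ell_i\leq x_i$ for all $i$. Since at most one $\ell_i$ vanishes, the family is not empty. There are two cases.

If $w_j=w_l=w_{\max}$ for two distinct indices, then $x_i=0$ and hence $\ell_i=0$. So $s$ and the slope of $S$ both equal the slope of $c_i$.

If $w_{\max}$ is attained at a single index $h$, then $2w_h$ exceeds $0$ and the other $2w_r$. So $(6.4)$ gives $x_i\leq\ell_i$, and therefore $x_i=\ell_i$, for all $i$. A slope is determined by the ratios of its intersection numbers with $c_1,c_2,c_3$. Thus $S$ has slope $s$ in this case too, and Theorem 3.1 is proved.

\section{On knots with generically finite skein module}

We begin with the known results needed for Theorem 3.3. We say that a Laurent polynomial in $m,l$ has slope $s$ if the maximum of $i-sj$ over its monomials $m^il^j$ is attained twice.
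\begin{description}
\item{\rm c)} Let ${\cal E}\subset({\mathbb C}^\times)^2$ be the Zariski closure of the set of pairs of eigenvalues of $\rho(\mu)$ and $\rho(\lambda)$ on a common eigenvector, for $\rho:\pi_1(X)\to SL_2({\mathbb C})$. It has dimension one, and its curve components are defined by the $A$--polynomial. Every slope of this polynomial is a boundary slope \cite{CCGLS}.
\item{\rm d)} ${\cal S}_{-1}(X)$ is a commutative algebra. Modulo nilpotents it is the coordinate ring of the character variety, a knot $\gamma$ corresponding to $-{\rm tr}\,\rho(\gamma)$ \cite{B,PrS}.
\item{\rm e)} Let $\zeta$ be a primitive $2N$--th root of unity, with $N$ odd. Threading each component of a link by $T_N$ gives a well defined linear map ${\cal S}_{-1}(X)\to{\cal S}_\zeta(X)$ \cite{BW,L2}.
\end{description}

Note that a product of two non-zero operators has slope $s$ if and only if one of the factors has. Indeed, the smallest and the largest index at which $\deg p_i-si$ is maximal are both additive under products. This holds for any non-zero value of $A$, and in the commutative case.
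\medskip

\noindent{\it Proof of Theorem 3.3} Let $s$ be a Jones slope, and let
$$\alpha=\sum_{i=0}^rp_i(A,M)L^i$$
be an operator of least order annihilating $J$, with polynomial coefficients. It has slope $s$, by Lemma 4.2. Suppose that the $A$--polynomial does not have slope $s$.

Multiply the $A$--polynomial by a factor $m-m_0$ for each isolated point $(m_0,l_0)$ of ${\cal E}$, and call the result $g$. Put
$$G(m,l)=g(m,l)\,g(m^{-1},l^{-1}).$$
Then $G$ vanishes on ${\cal E}$. It does not have slope $s$, because the $A$--polynomial is invariant under inversion up to a unit. Since $G$ is invariant under inversion, it is a polynomial in the traces of $\mu$, $\lambda$ and the simple curve $\nu$ of class $\mu+\lambda$. By d), after replacing $G$ by a power, there is a polynomial $f$ with
$$f\big(-m-m^{-1},\,-l-l^{-1},\,-ml-(ml)^{-1}\big)=G(m,l)$$
and $f(\mu,\lambda,\nu)\emptyset=0$ in ${\cal S}_{-1}(X)$. By e),
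$$f\big(T_N(\mu),T_N(\lambda),T_N(\nu)\big)\emptyset=0\quad\text{in }{\cal S}_\zeta(X).\eqno(7.1)$$

We next specialize the recursion at $\zeta$. Let $y_1,\dots,y_t$ generate ${\cal S}(X)[P^{-1}]$, and let $U$ be the $\Bbbk(M)$--span of all $L^iJ(y_j)$. It is finite dimensional and contains $J({\cal S}(X))$. Extend $J,LJ,\dots,L^{r-1}J$ to a basis of $U$.

Let $Q(A,M)$ be a common denominator for the coordinates of the $J(y_j)$ and for the matrices of $L^{\pm1}$ in this basis. We choose it divisible by $P(A,-M-M^{-1})$, and put
$$R={\mathbb C}[A^{\pm1},M^{\pm1}]\big[Q(A,A^{2j}M)^{-1}:j\in{\mathbb Z}\big].$$
The free $R$--module $U_R$ on our basis is stable under $L^{\pm1}$. By generic finiteness, it contains $J(y)$ for {\it every} $y\in{\cal S}(X)$.

Choose $\zeta$ as in e) such that $Q(\zeta,M)\neq0$ and no $p_i$ changes its degree in $M$ at $A=\zeta$. This excludes only finitely many values. Then $A\mapsto\zeta$ defines a homomorphism $R\to{\mathbb C}(M)$, and the operator $L$ descends to
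$$U_\zeta={\mathbb C}(M)\otimes_RU_R.$$
The map $J$ induces a map ${\cal S}_\zeta(X)\to U_\zeta$ satisfying $(2.2)$. Let $v$ be the image of $\emptyset$. The vectors $v,\dots,L^{r-1}v$ are linearly independent, and the specialization $\alpha_\zeta$ has order $r$ and annihilates $v$. By division with remainder, every operator annihilating $v$ is a left multiple of $\alpha_\zeta$. Since $\alpha_\zeta$ has slope $s$, so has every non-zero operator annihilating $v$.

On the other hand, $M^N$ and $L^N$ commute on $U_\zeta$. By $(2.2)$ and $\zeta^{N^2}=-1$, the elements $T_N(\mu)$, $T_N(\lambda)$, $T_N(\nu)$ act as
$$-M^N-M^{-N},\qquad L^N+L^{-N},\qquad M^NL^N+M^{-N}L^{-N}.$$
Thus $(7.1)$ says that $G(M^N,-L^N)v=0$. This operator is non-zero and does not have slope $s$, a contradiction. The last assertion of the theorem follows from c).
\medskip

To apply the theorem we need generic finiteness to persist under Dehn filling. The argument below is the one used for closed manifolds in \cite{D,DKS}, with the meridian of $K$ added to the ground ring.
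\medskip

\noindent{\bf 7.1. Proposition} {\sl Let $Y$ be the exterior of a link $K\cup C$ with $C$ unknotted and with meridians $\mu,\mu'$. Assume that ${\cal S}(Y)$ is finitely generated over ${\mathbb C}[A^{\pm1},\mu,\mu']$. Then, for all but finitely many $m$, the knot obtained from $K$ by $1/m$ surgery on $C$ has a generically finite skein module.}
\medskip

\noindent{\it Proof} Put $B={\mathbb C}[A^{\pm1},\mu]$, and let $y_1,\dots,y_t$ be generators. We use the elements $(v)$ of the boundary torus of $C$, whose longitude we call $\lambda'$. The elements $(v)y_i$ span ${\cal S}(Y)$ over $B$.

For each $i$, the elements $\lambda'^{\,j}y_i$, $j\geq0$, are linearly dependent over $B[\mu']$. So there is a non-trivial relation
$$\sum_vb_{i,v}\,(v)y_i=0,\qquad b_{i,v}=b_{i,-v}\in B.\eqno(7.2)$$
Let $\gamma$ be the filling curve, of class $\mu'+m\lambda'$, and put $\varphi(v)=\langle\gamma,v\rangle$. For all but finitely many $m$, the maximum of $\varphi$ on the support of $(7.2)$ is attained at a single point $v_i$, for each $i$. Put $P=\prod_ib_{i,v_i}$.

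Let $\varphi(w)>\varphi(v_i)$, and multiply $(7.2)$ by $(w-v_i)$. By $(2.1)$,
$$\sum_vA^{\langle w-v_i,v\rangle}b_{i,v}\,(w-v_i+v)y_i=0.$$
All terms with $v\neq v_i$ have $|\varphi(w-v_i+v)|<\varphi(w)$. By induction, ${\cal S}(Y)[P^{-1}]$ is spanned over $B[P^{-1}]$ by the $(w)y_i$ with $0\leq\varphi(w)\leq\varphi(v_i)$.

The skein module of the filled manifold is a quotient of ${\cal S}(Y)$, and $\mu$ is the meridian of the new knot. Since $\gamma$ bounds a disc, $(2.1)$ gives
$$A^{\varphi(w)}(w+\gamma)y_i+A^{-\varphi(w)}(w-\gamma)y_i=-(A^2+A^{-2})\,(w)y_i$$
in this quotient. So two elements suffice for each $i$ and each value of $\varphi$.
\medskip

\noindent{\it Proof of Corollary 3.4} The components of a two-bridge link are unknotted. L\^e and Tran \cite{LT} showed that the skein module of its exterior is free of finite rank over ${\mathbb C}[A^{\pm1},\mu,\mu']$. We may therefore apply Prop.\ 7.1 and Theorem 3.3.

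\end{document}
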